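# Boundedness and Hölder continuity of all weak solutions to a class of degenerate cross-diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Laurençot and Matioc constructed a bounded weak solution of the generalized thin film Muskat system for bounded initial data. We prove that, for all their parameters and in every dimension, *every* weak solution becomes bounded and Hölder continuous up to the boundary instantly. The initial data may be measures. For any number of species, the same conclusions hold for an open set of symmetric interaction matrices.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge1$, be a smooth bounded domain, and let $A$ be a symmetric positive definite $m\times m$ matrix. We study the Busenberg–Travis system
$$\partial_tu_i=\operatorname{div}(u_i\nabla p_i),\qquad p=Au,\qquad 1\le i\le m,\tag{1}$$
with no-flux boundary conditions. The generalized thin film Muskat system
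$$\partial_tf=\operatorname{div}(f\nabla(af+bg)),\quad \partial_tg=\operatorname{div}(g\nabla(cf+dg)),\qquad a,b,c,d>0,\ ad>bc,\tag{2}$$
is the case $u=(cf,bg)$, $A=\begin{pmatrix}a/c&1\\1&d/b\end{pmatrix}$.

A *weak solution* is a componentwise nonnegative $u\in L^2_{\rm loc}((0,\infty);H^1(\Omega))^m$ such that
$$\iint u_i\partial_t\psi=\iint u_i\nabla p_i\cdot\nabla\psi\qquad\text{for all }\psi\in C_c^\infty(\overline\Omega\times(0,\infty)).$$
It has initial datum $u^{in}$ if $u(t)\to u^{in}$ weakly as measures on $\overline\Omega$ when $t\to0$. Its spatial mean $\bar u$ and total mass $\mathfrak m=\sum_i\int_\Omega u_i$ are constant in time.

### Previous results

Laurençot and Matioc [1] proved that for bounded nonnegative data, (2) has a weak solution with
$$\|(f+g)(t)\|_\infty\le \frac db\,\frac{\max\{a,b\}}{\min\{c,d\}}\,\|f^{in}+g^{in}\|_\infty .$$
They proved weak–strong uniqueness in [2]. For the thin film Muskat system, local classical solutions are constructed in [3] and global small-data solutions in [4]. For arbitrary $m$, Geltner, Heitzinger and Jüngel [5] recently constructed bounded weak solutions in a special case, where a convex 1-homogeneous function provides an invariant region.

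For other cross-diffusion systems there are partial regularity results [6], and everywhere regularity results based on a scalar subsolution [7, 8]. In (1) the ratio of the eigenvalues of the diffusion matrix is unbounded wherever one species vanishes and another does not. To my knowledge, continuity of large-data solutions of (2) was not known.

### Main result

Write $\mathbf 1=(1,\dots,1)^T$.

**Theorem 1.** For all $m,N\ge1$ there is an open subset $\mathcal U$ of the symmetric positive definite $m\times m$ matrices which contains

* (a) when $m=2$, every such matrix with $a_{12}\ge0$, and hence every system (2);
* (b) every matrix $\operatorname{diag}(d_1,\dots,d_m)+\beta\mathbf 1\mathbf 1^T$ with $d_i>0$ and $\beta\ge0$.

For $A\in\mathcal U$ the following hold.

1. Every $m$-tuple of finite nonnegative measures on $\overline\Omega$ is the initial datum of a weak solution.
2. With $C=C(A,\Omega)$, every weak solution satisfies
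$$\|u(t)\|_\infty\le C\big(\mathfrak m+\mathfrak m^{2/(N+2)}t^{-N/(N+2)}\big),\qquad t>0.$$
If it has a bounded initial datum, then also $\|u(t)\|_\infty\le C\|u^{in}\|_\infty$.
3. There is $\gamma=\gamma(A,N)>0$ such that every weak solution satisfies
$$\|u\|_{C^\gamma(\overline\Omega\times[\tau,\infty))}\le C(A,\Omega,\mathfrak m,\tau)\qquad\text{for all }\tau>0 .$$
4. Every weak solution is smooth, up to $\partial\Omega$, on the relatively open set $\{\min_iu_i>0\}$. Moreover $\|u(t)-\bar u\|_\infty\le Ce^{-ct}$ for $t\ge1$, where $c,C>0$ depend only on $A,\Omega,\bar u$. In particular, if all $\bar u_i>0$, then $u$ is a positive classical solution after a time depending only on $A,\Omega,\bar u$.

Compared with [1, 5], boundedness is upgraded to Hölder continuity, the conclusions hold for all weak solutions (including those built in [1]), and the data may be measures. The Barenblatt solution, with only one species present, shows that the power of $t$ in part 2 is optimal and that solutions need not be $C^1$.

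For $m\ge3$ the theorem also goes beyond the invariant-region mechanism. Put $M(u)=\operatorname{diag}(u)A$. That mechanism uses a positive 1-homogeneous function whose gradient is a left eigenvector $\ell$ of $M$. Normalize $\ell_1=1$. At $u=e_1$ one finds $\partial_1\ell=0$ and
$$\partial_k\ell_j=a_{1k}(a_{11}a_{jk}-a_{1j}a_{1k})/a_{11}^3,\qquad j,k\ge2.$$
By the Frobenius condition, a smooth function of this kind can exist only if $(a_{12}-a_{13})(a_{11}a_{23}-a_{12}a_{13})=0$. This fails for almost every $A\in\mathcal U$.

We do not prove uniqueness, and we do not treat all positive definite matrices.

**Method.** The main new tools are an $\varepsilon$-regularity theorem valid at states where some species vanish (§3) and a family of entropies of linear growth (§4). Combining a scalar subsolution with $\varepsilon$-regularity follows the spirit of [7, 8]. We also use DiBenedetto's intrinsic scaling and L. Simon's method of proving estimates by blow-up and a Liouville theorem.

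**Notation.** We set $Q_r=B_r\times(-r^2,0]$, $\rho=\sum_i u_i$, $\vartheta=2/(N+2)$, $\mathbb R^m_+=[0,\infty)^m$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. On a ball, the Hölder and Sobolev inequalities give
$$\int v^2|h|^\vartheta\le C\|v\|_{H^1}^2\|h\|_1^\vartheta.\tag{3}$$
We use the Aubin–Lions lemma in the following form [9, Cor. 4]: a sequence bounded in $L^2H^1$, whose time derivatives are bounded in $L^1H^{-s}$ for some $s$, is precompact in $L^2L^2$.

## 2. Local solutions

A *local solution* on $B\times I$ is a nonnegative $u\in L^2(I;H^1(B))^m$ solving
$$\partial_tu_i=\operatorname{div}(u_iG\nabla p_i)$$
in distributions. Here $G(x)$ is a symmetric $N\times N$ matrix with $\frac12\le G\le2$ and $\operatorname{Lip}G\le1$. Constants will not depend on $G$.

The flux is integrable, so $t\mapsto\int u\psi$ is absolutely continuous for each test function $\psi$. This defines $u(t)$ for every $t$, a priori as a measure, and shows that $u\in L^\infty_tL^1_{\rm loc}$. The class of local solutions is invariant under
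$$u\mapsto\mu^{-1}u(x_0+rx,\ t_0+r^2t/\mu),\qquad \mu>0,\ 0<r\le1.\tag{4}$$
If $G$ is constant, every $r>0$ is allowed.

The coefficient $G$ takes care of the boundary. Near a point of $\partial\Omega$ take normal coordinates $(y',s)$, where $s=\operatorname{dist}(\cdot,\partial\Omega)$, with volume element $J\,dy'ds$. Put $y_N=\int_0^sJ$. Then $dx=dy$, and (1) takes the above form with $G_{kl}=\nabla y_k\cdot\nabla y_l$. We may arrange that $G$ is the identity at the base point. For $k<N$, $G_{kN}$ vanishes on $\{y_N=0\}$. Reflect these entries and their transposes oddly, and reflect $u$ and the other entries evenly. The reflected $G$ is Lipschitz, so after a fixed dilation we obtain a local solution.

**Definition.** The matrix $A$ is *regular* if there is $\gamma>0$ such that, for every $\Lambda$, each local solution in $Q_1$ with $\|u\|_{L^\infty L^1}\le\Lambda$ satisfies
$$\sup_{-1/4<t\le0}\|u(t)\|_{C^\gamma(B_{1/2})}\le C(\Lambda).$$

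Positive multiples of regular matrices are regular. For a partition $\{1,\dots,m\}=I\cup J$ into nonempty sets, we call $A_{II}-A_{IJ}A_{JJ}^{-1}A_{JI}$ a *proper Schur complement* of $A$.

**Theorem 2.**

* (i) The matrices in (a) and (b), and their proper Schur complements, are regular.
* (ii) If $A_0$ and its proper Schur complements are regular, then so is every symmetric matrix near $A_0$.

We will take $\mathcal U$ to be the interior of the set of regular matrices.

**Lemma 3 (chain rule).** Let $u$ be a local solution and $\Phi\in C^2(\mathbb R^m_+)$. Suppose that $u$ is bounded, or that $D\Phi$ and all $u_j\partial_{ij}\Phi$ are bounded on $\mathbb R^m_+$. Then, with $\xi^l=\sum_k(G^{1/2})_{lk}\partial_ku$,
$$\partial_t\Phi(u)=\operatorname{div}\Big(\sum_i\partial_i\Phi(u)\,u_iG\nabla p_i\Big)-\sum_lD^2\Phi(u)\big(\xi^l,M(u)\xi^l\big).$$

*Proof.* We use the commutator argument of DiPerna and Lions. Let $v=u_i$ and $Z=G\nabla p_i$, and let a subscript $\epsilon$ denote convolution in space with a standard mollifier $\eta_\epsilon$. Then
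$$\operatorname{div}\big((vZ)_\epsilon-v_\epsilon Z_\epsilon\big)(x)=\int\nabla\eta_\epsilon(x-y)\cdot Z(y)\,(v(y)-v_\epsilon(x))\,dy-\nabla v_\epsilon\cdot Z_\epsilon .$$
The local $L^1$ norm of this expression is at most $C\|\nabla v\|_2\|Z\|_2$. It tends to zero for smooth $v,Z$, hence for all $v,Z$ by density. Thus $\partial_tv_\epsilon=\operatorname{div}(v_\epsilon Z_\epsilon)+o(1)$ in $L^1_{\rm loc}$.

Multiply by $\partial_i\Phi(u_\epsilon)$ and sum over $i$. The factors $\partial_i\Phi(u_\epsilon)$ and $u_{i,\epsilon}\partial_{ij}\Phi(u_\epsilon)$ are bounded and converge a.e., while $u_\epsilon$, $\nabla u_\epsilon$ and $Z_\epsilon$ converge in $L^2_{\rm loc}$. So we may pass to the limit. ∎

The next estimate does not depend on the size of $u$.

**Lemma 4.** Let $u$ be a local solution in $Q_2$, and put $O(t)=\inf_{k\in\mathbb R^m}\|u(t)-k\|_{L^1(B_2)}$. For some $\beta=\beta(N)\in(0,1)$,
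$$\iint_{Q_1}|\nabla u|^2\le C\int_{-4}^0(O^\beta+O^2)\,dt .$$
The constant is locally uniform in $A$.

*Proof.* Let $q=2+2/N$ and $q^*=2+4/N$, and define $\theta\in(0,1)$ by $1/q=\theta/q^*+1-\theta$. Fix an integer $l$ with $l\theta\le l-2$. Take $\eta\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$, and put $\phi=\eta^{2l}$. Set
$$k(t)=\frac{\int\phi u}{\int\phi},\quad v=u-k,\quad X=\|\eta^{l-2}v\|_q,\quad Y=\|\eta^l\nabla u\|_2,\quad R_i=\frac{u_i+\epsilon}{k_i+\epsilon}.$$

By Jensen's inequality, $H=\sum_i\int\phi\,(u_i+\epsilon)\log R_i\ge0$. By (3), $u\in L^{2+\vartheta}$ locally in space. Hence Lemma 3 extends to $(u_i+\epsilon)\log(u_i+\epsilon)$, by cutting off its second derivative at infinity and using dominated convergence. We obtain
$$H'+\sum_i\int\phi\,\frac{u_i}{u_i+\epsilon}\nabla u_i\cdot G\nabla p_i=-\sum_i\int u_i\log R_i\ \nabla\phi\cdot G\nabla p_i .$$

We have the elementary bound $(u_i+\epsilon)|\log R_i|\le|v_i|(1+\log_+R_i)$. Since $\int\phi R_i=\int\phi$, the function $\eta(1+\log_+R_i)$ is bounded in each $L^s$, $s<\infty$, independently of $u$ and $\epsilon$. By Hölder's inequality, $H\le CX$ and the right side above is at most $CXY$.

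Multiply by $\chi^2$, where $\chi(t)\in[0,1]$ is smooth, $\chi(-4)=0$, and $\chi=1$ on $[-1,0]$. Integrate and let $\epsilon\to0$. Since $\nabla u_i=0$ a.e. on $\{u_i=0\}$ and $A$ is positive definite,
$$\int\chi^2Y^2\le C\int(\chi X+\chi^2XY).$$
Finally,
$$X\le\|\eta^lv\|_{q^*}^\theta\|v\|_1^{1-\theta}\le C(X+Y)^\theta O^{1-\theta},$$
so $X\le C(O+Y^\theta O^{1-\theta})$. Young's inequality gives the claim with $\beta=2(1-\theta)/(2-\theta)$. ∎

By scaling and covering, a bound in $L^\infty L^1(Q_1)$ therefore gives a bound in $L^2H^1(Q_r)$ for each $r<1$.

## 3. An ε-regularity theorem

**Proposition 5.** Let $A_0$ be symmetric positive definite and let $k\in\mathbb R^m_+$. Assume that the proper Schur complements of $A_0$ are regular. If $k=0$, assume also that $A_0$ is regular. Let $\alpha\in(0,\frac12]$ be smaller than the Hölder exponents of these regular matrices.

Then there are $\varepsilon,C>0$ with the following property. If $A$ is symmetric with $|A-A_0|\le\varepsilon$, and $u$ is a local solution for $A$ in $Q_4$ with $\|u-k\|_{L^2H^1(Q_4)}\le\varepsilon$, then
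$$\sup_{-1<t\le0}\|u(t)\|_{C^\alpha(B_1)}\le C.$$

We prove a Morrey estimate by induction on scales. In a blow-up, the pressures of the large species become constant in space, and the remaining species solve the system for a Schur complement. Throughout, $\varepsilon\le1$ is small enough that $A\ge A_0/2$.

### 3.1. A frequency-localized estimate

Fix the following functions.

* $\chi\in C_c^\infty(B_4;[0,1])$, with $\chi=1$ on $B_3$.
* A real radial $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\hat\varphi=1$ near $0$. We write $\varphi_r=r^{-N}\varphi(\cdot/r)$.
* A nonnegative $\omega\in C_c^\infty(B_1)$ of integral one, positive on $\overline{B_{1/2}}$. We write $\bar U(s)=\int\omega\,U(\cdot,s)$.

Put $\tilde u=\chi u$ and $u^{[r]}=\varphi_r*\tilde u$, with convolution in space. For $z=(x,t)$ and $r\le1/100$ set
$$U^{z,r}(y,s)=r^{-\alpha}\tilde u(x+ry,\ t+r^{2-\alpha}s),$$
$$\mathcal M(z,r)=\iint_{Q_1}|\nabla U^{z,r}|^2=r^{-N-\alpha}\int_{t-r^{2-\alpha}}^t\int_{B_r(x)}|\nabla\tilde u|^2 .$$
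Call $z\in Q_2$ *$r$-good* if

* $\mathcal M((x',t),r)\le1$ whenever $|x'-x|\le\sqrt r$, and
* $|u^{[2r]}(x,t')|\le|k|+1$ whenever $t-r\le t'\le t$.

Let $z$ be $r$-good and $U=U^{z,r}$. Define $g(s)^2=\int\langle y\rangle^{-2N-2}|\nabla U|^2dy$. Then
$$\int_{-1}^0g^2\le C.\tag{5}$$
Indeed, the region $|y|\le r^{-1/2}$ is controlled by goodness, and the rest contributes at most $Cr^{N+1}r^{-N-\alpha}$.

For $R\ge1$, Poincaré's inequality gives $\int_{B_R}|U-\bar U|^2\le CR^{N+2}\int_{B_R}|\nabla U|^2$. Hence, with $\ell=3N+5$ and any Schwartz function $\psi$,
$$\int\langle y\rangle^{-\ell}|U-\bar U|^2\le Cg^2,\qquad\Big|\psi*U(0,s)-\bar U(s)\!\int\!\psi\Big|\le C_\psi\, g(s).\tag{6}$$
In particular, taking $\psi=\varphi_2$ gives $|\bar U|\le C(r^{-\alpha}+g)$. Integrating $\nabla U$ along segments also gives
$$\|U-\varphi_\delta*U\|_{L^2(B_1)}\le C\delta g,\qquad0<\delta\le1.\tag{7}$$

**Lemma 6.** Let $z$ be $r$-good, and let $\psi$ be real with $\hat\psi\in C_c^\infty(\mathbb R^N\setminus\{0\})$. Then $U=U^{z,r}$ satisfies
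$$|\psi*U(0,0)|^2+\sum_i\int_{-1/2}^0\bar U_i(s)\,|\psi*(AU)_i(0,s)|^2\,ds\le C_\psi .$$

*Proof.* Let $G_0=G(x)$. Rescale the equation
$$\partial_t\tilde u_i=\operatorname{div}(\tilde u_iG\nabla p_i)-u_i\nabla\chi\cdot G\nabla p_i$$
and write the result as
$$\partial_sU_i-\bar U_i\operatorname{div}(G_0\nabla(AU)_i)=\operatorname{div}E_i+E_i',$$
where $E'$ comes from the term containing $\nabla\chi$.

For $|y|\le1/r$ we have $E'=0$ and $E_i=(U_iG(x+ry)-\bar U_iG_0)\nabla(AU)_i$. In this region,
$$|E|\le C\big(|U-\bar U|+r|y||\bar U|\big)|\nabla U|\le C\big(|U-\bar U|+|y|(1+g)\big)|\nabla U| .$$
On $\{|y|>1/r\}\times(-1,0)$, the bounds $\|u\|_{L^2H^1}\le C$ and $\|\bar U\|_{L^2(-1,0)}\le Cr^{-\alpha}$ give $\|E\|_1+\|E'\|_1\le Cr^{-N-2}$. Together with (5) and (6), these estimates yield
$$\int_{-1}^0e(s)\,ds\le C,\qquad e(s):=\int\langle y\rangle^{-\ell}(|E|+|E'|)\,dy .$$

Let $\phi=\langle\delta y\rangle^{-2\ell}$ with $0<\delta\le1$, and let $\|\cdot\|$ be the norm of $L^2(\phi\,dy)$. We have $\phi^{1/2}(y)\le C\phi^{1/2}(y')\langle y-y'\rangle^\ell$. Therefore convolution with a Schwartz function maps both $L^2(\phi\,dy)$ and $L^1(\phi^{1/2}dy)$ to $L^2(\phi\,dy)$, with bounds independent of $\delta$.

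Put $v=\psi*U=\psi*(U-\bar U)$ and $\pi=Av$. Their Fourier transforms are supported in a fixed annulus. Thus $v=\Theta_0*v$ and $\pi_i=\sum_l\Theta_l*\partial_l\pi_i$ for fixed Schwartz functions $\Theta_0,\dots,\Theta_N$. Consequently, uniformly in $\delta$,
$$|v(0,s)|\le C_\psi\|v\|,\qquad|\pi_i(0,s)|+\|\pi_i\|\le C_\psi\|\nabla\pi_i\| .$$

Convolve the equation with $\psi$, test with $\phi\pi_i$, and sum over $i$. Since $|\nabla\phi|\le C\delta\phi$, the term containing $\nabla\phi$ is at most $C_\psi\delta\sum_i\bar U_i\|\nabla\pi_i\|^2$. Fix $\delta=\delta(\psi)$ small enough to absorb it. By the symmetry of $A$,
$$\frac d{ds}\int\phi\,v\cdot Av+c\sum_i\bar U_i\|\nabla\pi_i\|^2\le C_\psi\, e(s)\|v\| .$$
By (5) and (6), $\|v(s_0)\|\le C_\psi$ for some $s_0\in(-1,-\frac12)$. Integrating from $s_0$ proves the lemma. ∎

Apply Lemma 6 to $\psi=\varphi-\varphi_2$ and to its first derivatives. At every $r$-good point we get
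$$|u^{[r]}-u^{[2r]}|+r|\nabla(u^{[r]}-u^{[2r]})|\le C_1r^\alpha.\tag{8}$$

### 3.2. Induction on scales

From now on, the scales $r,R,L$ in this section are powers of $2$. Let $\kappa=\min(1,\frac12\max_i k_i)$ if $k\ne0$, and $\kappa=1$ otherwise. Fix $r_1\le1/100$ such that
$$C_1\sum_{R\le r_1}R^\alpha\le\frac\kappa2,\qquad|\varphi_{2r_1}*(\chi k)-k|\le\frac\kappa4\ \text{ on }B_{5/2}.$$
The function $u^{[2r_1]}-\varphi_{2r_1}*(\chi k)$ and its time derivative are $O(\varepsilon)$ in $L^1_tC^1_x$. So for small $\varepsilon$,
$$|u^{[2r_1]}-k|\le\kappa/2,\qquad|\nabla u^{[2r_1]}|\le C\qquad\text{on }Q_{5/2}.$$

Put $D^a_r=B_{1+a\sqrt r}\times(-1-a\sqrt r,0]$, and consider the statement
$$(H_r):\qquad\mathcal M(\cdot,R)\le1\ \text{ on }D_R^{10}\quad\text{for all }r\le R\le r_1 .$$
Assume $(H_r)$, and let $r\le R\le r_1$. If $|u^{[2R]}-k|\le\kappa$ on $D^9_{2R}$, then all points of $D^9_R$ are $R$-good, because $9\sqrt R+R\le9\sqrt{2R}$. Downward induction on $R$, using (8) and the choice of $r_1$, shows that this holds for every $R\in[r,r_1]$. Summing (8), we obtain on $D_r^9$
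$$|u^{[r]}-k|\le\kappa,\qquad|\nabla u^{[R]}|\le CR^{\alpha-1}\quad(r\le R\le r_1),\tag{9}$$
$$|u^{[r]}(x,t)-u^{[r]}(x',t)|\le C\sum_R\min\big(R^\alpha,|x-x'|R^{\alpha-1}\big)\le C|x-x'|^\alpha.\tag{10}$$

**Claim.** There is $r_0\in(0,r_1]$ such that $(H_r)$ implies $(H_{r/2})$ whenever $r,\varepsilon\le r_0$.

The Claim implies Proposition 5. Indeed, if also $\varepsilon^2\le r_0^{N+\alpha}$, then $(H_{r_0})$ holds. So $(H_r)$ holds for all small $r$, and we let $r\to0$ in (9) and (10).

*Proof of the Claim.* Suppose it fails. Then there are $\varepsilon_n,r_n\to0$, matrices $A_n\to A_0$, solutions $u_n$ satisfying $(H_{r_n})$, and points $z_n\in D^{10}_{r_n/2}$ with $\mathcal M(z_n,r_n/2)>1$. Let $U_n=U^{z_n,r_n}$ be the rescalings of $u_n$. Then
$$\iint_{Q_1}|\nabla U_n|^2\ge2^{-N-\alpha}.\tag{11}$$

Below, "locally" refers to compact subsets of $\mathbb R^N\times(-\infty,0]$. Since $10/\sqrt2<9$, each such set corresponds, for large $n$, to a subset of $D^9_{r_n}$. On it, $U_n$ is a local solution, and (5)–(7) and Lemma 6 may be centred at any of its points. Along a subsequence, the coefficients $G_n$ converge locally uniformly to a constant matrix, and $Z_n=U_n-\bar U_n$ converges weakly in $L^2H^1$, locally, to some $Z$.

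*Step 1: large and small species.* Every local solution $U$ satisfies
$$\Big|\frac d{ds}\log(1+\bar U_i)\Big|\le C\big(\|\nabla U\|_{L^2(B_1)}+\|\nabla U\|_{L^2(B_1)}^2\big).\tag{12}$$
This follows by testing the equation with $\omega$ and using Poincaré's inequality. So, along a subsequence, the indices split into two sets $I$ and $J$:

* for $i\in I$, $\bar U_{n,i}$ is locally bounded;
* for $j\in J$, $\bar U_{n,j}\to\infty$ locally uniformly.

If $k\neq0$ and $k_j=\max_ik_i$, then (9) and (6) give $\bar U_{n,j}\ge r_n^{-\alpha}k_j/2-Cg_n$. Hence $J\ne\emptyset$ when $k\neq0$.

*Step 2: the pressures of the large species.* Let $j\in J$ and $P_n=(A_nZ_n)_j$. Let $\psi$ be as in Lemma 6. Apply that lemma to translates of $\psi$, centred at the points $(0,s_0)$ with $s_0=0,-\frac12,-1,\dots$. Since $\bar U_{n,j}\to\infty$, we get $\psi*P_n(y,\cdot)\to0$ in $L^2_{\rm loc}$ for each $y$. By (5), (6) and dominated convergence in $y$, $\psi*P_n\to0$ locally in $L^2(dy\,ds)$.

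Now decompose
$$P_n=(P_n-\varphi_\delta*P_n)+(\varphi_\delta-\varphi_L)*P_n+\varphi_L*P_n$$
on a fixed cylinder, with $n$ large. The first term is $O(\delta)$ in $L^2$ by (7). The second tends to zero in $L^2$. The third has gradient $O(L^{\alpha-1})$ by (9). Also $\int\omega P_n=0$ at each time. Letting $n\to\infty$, and then $\delta\to0$ and $L\to\infty$, gives
$$(A_nZ_n)_J\to0\quad\text{locally in }L^2.\tag{13}$$

*Step 3: the small species.* Suppose $I\ne\emptyset$. By the Aubin–Lions lemma, a subsequence of $(U_n)_I$ converges locally in $L^2$ to some $W\ge0$, with $\nabla W=\nabla Z_I$. By (13), $(A_0Z)_I=A'Z_I$. Here $A'$ is the Schur complement associated with $I,J$, or $A'=A_0$ if $J=\emptyset$. Thus $W$ is a local solution for $A'$ on $\mathbb R^N\times(-\infty,0]$, with constant $G$. By the hypotheses and Step 1, $A'$ is regular with an exponent $\gamma>\alpha$.

For $L\ge1$ put $W^L(y,s)=L^{-\alpha}W(Ly,L^{2-\alpha}s)$. This is again a local solution. Since $\mathcal M(z_n,Lr_n)\le1$ for large $n$,
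$$\iint_{Q_1}|\nabla W^L|^2\le1 .$$
For $i\in I$, (10) and (6) give
$$U_{n,i}(y,s)\le|U_n-\varphi*U_n|(y,s)+C|y|^\alpha+\bar U_{n,i}(s)+Cg_n(s).$$
Using (5) and (7) on unit balls covering $B_L$, we deduce
$$L^{-N}\int_{-1}^0\int_{B_L}|W|\le CL^\alpha,$$
with $C$ independent of $L$. So the $\omega$-mean of $W^L$ is at most $C$ at some time in $[-1,0]$. By (12), it is bounded on all of $[-1,0]$, uniformly in $L$.

Hence $W^L$ is bounded in $L^\infty L^1(Q_{1/2})$. Regularity of $A'$ now gives, for fixed $y,y',s$ and large $L$,
$$|W(y,s)-W(y',s)|\le CL^{\alpha-\gamma}|y-y'|^\gamma .$$
Letting $L\to\infty$ shows that $W$ is constant in space. Therefore $(Z_n)_I\to0$ locally in $L^2$.

*Step 4: contradiction.* The matrix $(A_0)_{JJ}$ is invertible, so Steps 2 and 3 show that $Z_n\to0$ in $L^2(Q_2)$. Lemma 4 then gives $\iint_{Q_1}|\nabla U_n|^2\to0$, contradicting (11). ∎

**Proof of Theorem 2(ii).** Take $\varepsilon$ from Proposition 5 with $k=0$, and let $|A-A_0|\le\varepsilon$. A local solution in $Q_1$ with $\|u\|_{L^\infty L^1}\le\Lambda$ is bounded in $L^2H^1(Q_{3/4})$ by Lemma 4. Apply (4) at any point of $Q_{1/2}$, with $r=1/64$ and $\mu\ge1$. The squared $L^2H^1(Q_4)$ norm of the rescaled solution is at most $C(\Lambda)/\mu$. For $\mu=\mu(\Lambda)$ large, Proposition 5 applies and gives the required bound. ∎

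## 4. Entropies for matrices with equal off-diagonal entries

In this section $A=\operatorname{diag}(d_i)+\mathbf 1\mathbf 1^T$ is positive definite. The $d_i$ need not be positive, but $d_i>-1$, and $d_i+d_l>0$ for $i\ne l$.

For $\xi\in\mathbb R^m$, a prime on a function of $u$ denotes its derivative in the direction $\xi$. We put
$$\pi=A\xi,\qquad\pi_i=d_i\xi_i+\rho',\qquad\mathcal D(u,\xi)=\sum_iu_i\pi_i^2=\xi\cdot AM(u)\xi .$$

### 4.1. A strict subsolution

Homogeneous functions like $w$ below appear in [5], and implicitly in [1]. We need the strict inequality (14).

**Lemma 7.** There are positive, smooth, 1-homogeneous functions $w,\lambda$ on $\mathbb R^m_+\setminus\{0\}$ and a number $K\ge3$ such that $Dw\,M=\lambda\,Dw$, and $V=w^K$ satisfies
$$D^2V(\xi,M\xi)\ge c\,w^{K-2}\,\mathcal D(u,\xi).\tag{14}$$

*Proof.* Let $\lambda>\max(0,\max_id_iu_i)$ solve
$$\sum_iu_i/\tau_i=1,\qquad\tau_i=\lambda-d_iu_i .$$
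On this half-line the sum decreases strictly to $0$ from a limit larger than $1$, because $d_i>-1$. So $\lambda$ is well defined, smooth and 1-homogeneous. Set
$$w=e^W,\qquad W=\log\lambda+\sum_i\int_0^{u_i}\frac{dt}{\lambda-d_it}.$$
Then $w$ is 1-homogeneous. The partial derivative of this expression for $W$ with respect to $\lambda$ is $\lambda^{-1}(1-\sum u_i/\tau_i)=0$. Hence $\partial_iW=1/\tau_i$. The eigenvector identity follows from $\sum_iu_ia_{ij}/\tau_i=1+d_ju_j/\tau_j=\lambda/\tau_j$.

Put $y_i=\tau_i'$, $\sigma=\lambda'+\rho'$ and $Y=(\sum u_iy_i^2/\tau_i^2)^{1/2}$. Then $\pi_i=\sigma-y_i$. Differentiating the equation for $\lambda$ gives $W'=\sum u_iy_i/\tau_i^2$. Therefore
$$D^2W(\xi,M\xi)=-\sum_iu_iy_i\pi_i/\tau_i^2=Y^2-\sigma W'.$$
The eigenvector identity reads $\lambda W'=\sigma-\sum u_iy_i/\tau_i$, so $|\sigma-\lambda W'|\le\rho^{1/2}Y$.

Choose $K\ge3$ with $(K-1)\lambda\ge\rho$. Then
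$$\frac{D^2V(\xi,M\xi)}{KV}=K\lambda W'^2+Y^2-\sigma W'\ge\tfrac12(\rho W'^2+Y^2).$$
On the other hand, $\mathcal D\le2\rho\sigma^2+2\sum u_iy_i^2\le C\rho^2(\rho W'^2+Y^2)$. Since $w$ is comparable to $\rho$, this proves (14). ∎

### 4.2. Entropies of linear growth

Lemma 3 does not apply to $V$, or to the polynomial entropies of [1], for a solution not yet known to be bounded. The following entropies fill this gap.

**Lemma 8.** For each integer $j\ge1$ there is a smooth $\Phi$ on $\mathbb R^m_+$, with $\Phi(0)=0$ and all $u_h\partial_{ih}\Phi$ bounded, such that
$$|D\Phi|\le C\min(\rho,1)^{j+1},\qquad\Phi\ge c\min(\rho,1)^{j+2},\qquad D^2\Phi(\xi,M\xi)\ge c\rho^j1_{\{\rho\le1\}}\mathcal D(u,\xi).$$

*Proof. Step 1: a generating function.* Let $s_0=\max(0,\max_i(-d_iu_i))$, and define
$$F(s)=\log s-\sum_i\int_0^{u_i}\frac{dt}{s+d_it},\qquad\text{so that}\qquad s\,\partial_sF=1+\sum_i\frac{u_i}{s+d_iu_i}.$$
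The function $F$ is an increasing bijection from $(s_0,\infty)$ onto $\mathbb R$. For $\zeta>0$, define $S=S(u,\zeta)$ by $F(S)=\log\zeta$. It is real analytic and 1-homogeneous in $(u,\zeta)$. Put
$$\tau_i=S+d_iu_i,\qquad\theta_i=u_i/\tau_i,\qquad n=1+\sum_i\theta_i,\qquad\kappa=S/n .$$
Then $\partial_iS=\kappa/\tau_i$ and $\zeta\partial_\zeta S=\kappa$. In particular, $S(u,1)=1+\rho+O(\rho^2)$ near $u=0$.

Let $z_i=\tau_i'/\tau_i$ and $\bar z=n^{-1}\sum\theta_iz_i$. We have $\sum\xi_i/\tau_i=nS'/S$ and $d_i\xi_i=\tau_iz_i-S'$. These identities give $\kappa'/\kappa=\bar z$ and
$$\rho'=S\sum\xi_i/\tau_i+\sum\theta_id_i\xi_i=S'+\sum u_iz_i .$$
Consequently
$$(\partial_iS)'=\frac\kappa{\tau_i}(\bar z-z_i),\qquad\pi_i=\tau_iz_i+\sum_lu_lz_l.\tag{15}$$
Since $\sum\theta_i(z_i-\bar z)=\bar z$, it follows that
$$-D^2S(\xi,M\xi)=\kappa\sum_i\theta_i(z_i-\bar z)\pi_i=\kappa\sum_iu_iz_i^2 .$$

Let $T=\operatorname{diag}(\sqrt{u_i})$. The second identity in (15) says $\pi=(S+AT^2)z$, so $T\pi=(S+TAT)Tz$. Thus $\Psi_\zeta=\zeta(\zeta+\rho-S(\cdot,\zeta))$ satisfies
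$$D^2\Psi_\zeta(\xi,M\xi)=\zeta\kappa\,\big|(S+TAT)^{-1}T\pi\big|^2,\qquad|T\pi|^2=\mathcal D.\tag{16}$$

*Step 2: derivative bounds.* Let $\sigma_i=S/\tau_i=1-d_i\theta_i\le n$. Then $0<\partial_iS=\sigma_i/n\le1$.

Now take $\xi=u_he_h$. Then $0\le S'\le S$ and $|d_i\xi_i|\le|\tau_i-S|$, so $|z_i|\le1+2\sigma_i$. By (15),
$$u_h\partial_{ih}S=\frac{\sigma_i}{n^2}\Big(\sum_{l\ne i}\theta_l(z_l-z_i)-z_i\Big).$$
After relabelling, $d_l>0$ for $l\ge2$. For these $l$, the quantities $\theta_l,\sigma_l,z_l$ are bounded. Also $\theta_1,\sigma_1,|z_1|\le3n$. Hence the displayed expression is bounded, both for $i=1$ and for $i\ge2$.

*Step 3: dependence on $\zeta$.* Fix $u\ne0$. The function $F$ is holomorphic in the upper half-plane $\mathbb H$. It has no critical point there, since $\operatorname{Im}(s\,\partial_sF)<0$. Moreover,
$$\operatorname{Im}F(s)=\arg s+\sum_i\int_0^{u_i}\frac{\operatorname{Im}s}{|s+d_it|^2}\,dt\ge\arg(s-s_0).$$
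This is clear if $s_0=0$. If $s_0=-d_1u_1>0$, the term $i=1$ equals $|d_1|^{-1}(\arg(s-s_0)-\arg s)$, and $|d_1|<1$.

So $\liminf\operatorname{Im}F\ge\pi$ at real points to the left of $s_0$. At real points to the right of $s_0$, $\operatorname{Im}F\to0$. At $s_0$ and at $\infty$, $|F|\to\infty$. Thus $F$ is a proper local homeomorphism, hence a covering, over the strip $\{0<\operatorname{Im}<\pi\}$. The strip is simply connected. By Schwarz reflection, $S(u,\cdot)$ therefore extends holomorphically to $\mathbb C\setminus(-\infty,0]$ and maps $\mathbb H$ into $\mathbb H$.

We use the Stieltjes representation [10, Ch. 7]. It states that a holomorphic function on $\mathbb C\setminus(-\infty,0]$, nonnegative on $(0,\infty)$ and with nonpositive imaginary part on $\mathbb H$, equals a constant plus $\int_{[0,\infty)}(\zeta+t)^{-1}d\nu(t)$ for some measure $\nu\ge0$.

Apply this to $(S+\ell)^{-1}$, where $\ell\in[0,C\rho]$ is an eigenvalue of $TAT$. Since $S(u,\zeta)=\zeta S(u/\zeta,1)$, this function is holomorphic for $|\zeta|>C\rho$, with expansion $\zeta^{-1}-(\rho+\ell)\zeta^{-2}+\cdots$. Hence
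$$\frac1{S+\ell}=\int\frac{d\nu_\ell(t)}{\zeta+t},$$
where $\nu_\ell$ is a probability measure on $[0,C\rho]$ with mean $\rho+\ell\ge\rho$. Differentiating in $\zeta$ gives
$$\frac{\zeta\kappa}{(S+\ell)^2}=\int\frac{d\nu_\ell(t)}{(1+t/\zeta)^2}.\tag{17}$$

*Step 4: finite differences.* Define
$$\Phi=\sum_{l=0}^j(-1)^l\binom jl\Psi_{1/(l+1)} .$$
We have $\Psi_{1/(l+1)}(u)=(l+1)^{-2}\Psi_1((l+1)u)$ and $\Psi_1=O(\rho^2)$. So all Taylor terms of $\Phi$ of degree less than $j+2$ cancel. With Step 2, this gives the asserted upper bounds.

The mean value theorem for finite differences gives, for $t\ge0$,
$$\sum_{l=0}^j(-1)^l\binom jl\big(1+(l+1)t\big)^{-2}\ge t^j\big(1+(j+1)t\big)^{-j-2}.$$
Diagonalize $TAT$ in (16) and use (17). Since $\nu_\ell$ is supported in $[0,C\rho]$ and $\int t^jd\nu_\ell\ge\rho^j$ by Jensen's inequality, we obtain the lower bound for $D^2\Phi(\xi,M\xi)$.

That bound says that $H=D^2\Phi-c\rho^j1_{\{\rho\le1\}}A$ satisfies $H(\xi,M\xi)\ge0$ for all $\xi$. When all $u_i>0$, $M$ has positive spectrum. Then $H(e^{-tM}\xi,e^{-tM}\xi)$ decreases to $0$ as $t\to\infty$, so $H\ge0$. Integrating along rays gives the lower bound for $\Phi$, which extends to $\mathbb R^m_+$ by continuity. ∎

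## 5. Proof of Theorem 2(i)

Let $A$ be as in §4. For a local solution $u$ we abbreviate $w=w(u)$, $V=V(u)$, $\lambda=\lambda(u)$ and $\mathcal D=\sum_iu_i|\nabla p_i|^2$. Since $\lambda\nabla w=Dw\,M\nabla u$,
$$|M\nabla u|^2\le Cw\mathcal D,\qquad w|\nabla w|^2\le C\mathcal D\le C'w|\nabla u|^2.\tag{18}$$
Whenever Lemma 3 applies to $h(V)$ with $h'\ge0$, Lemma 7 gives
$$\partial_th(V)-\operatorname{div}(\lambda G\nabla h(V))\le-h''(V)\lambda\,\nabla V\cdot G\nabla V-c\,h'(V)w^{K-2}\mathcal D.\tag{19}$$

**Proposition 9.** A local solution in $Q_1$ with $\|u\|_{L^\infty L^1}\le\Lambda$ satisfies $|u|\le C(\Lambda)$ in $Q_{3/4}$.

*Proof.* Let $\hat w=\max(w,1)$. Consider the property
$$(P_q):\qquad\operatorname*{ess\,sup}_{-r^2<t<0}\int_{B_r}\hat w^q+\iint_{Q_r}\hat w^{q-2}\mathcal D\le C(q,r,\Lambda)\quad\text{for all }r<1.$$
Lemma 4 and (18) give $(P_1)$.

Assume $(P_q)$ for some $q\ge1$, and put $\tilde q=q(1+\vartheta/2)$. By (18) and Poincaré's inequality, $\hat w^{(q+1)/2}$ is bounded in $L^2H^1(Q_r)$. By (3), $\hat w^{q+1+\vartheta q}$ is bounded in $L^1(Q_r)$. Hence so are $\hat w^{\tilde q}$ and
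$$\hat w^{\tilde q-1}|M\nabla u|\le C\big(\hat w^{q-2}\mathcal D\big)^{1/2}\,\hat w^{(q+1+\vartheta q)/2}.$$

Take $\Phi$ from Lemma 8 with $j+2>\tilde q$, and set
$$\Phi_L(u)=\int_1^L\zeta^{\tilde q-1}\Phi(u/\zeta)\,d\zeta .$$
Lemma 3 applies to $\Phi_L$. Uniformly in $L$, we have $0\le\Phi_L\le C\rho^{\tilde q}$ and $|D\Phi_L|\le C\rho^{\tilde q-1}$. Both $\Phi_L$ and $D^2\Phi_L(\xi,M\xi)$ are nonnegative and increase with $L$. On $\{\rho\ge1\}$ their limits are at least $c(\rho^{\tilde q}-1)$ and
$$c\int_\rho^\infty\zeta^{\tilde q-3}(\rho/\zeta)^j\,d\zeta\ \mathcal D(u,\xi)=c'\rho^{\tilde q-2}\mathcal D(u,\xi),$$
respectively. Test the chain rule with a cutoff function and let $L\to\infty$. This gives $(P_{\tilde q})$. Therefore $(P_q)$ holds for all $q\ge1$.

We may now use (19) for every smooth nondecreasing $h$ whose first two derivatives grow polynomially. To see this, cut off $h'$ at infinity and pass to the limit, using $(P_q)$ and dominated convergence. Smoothing the corner, we may take $h(V)=\max(V,1)^{q/K}=\hat w^q$ with $q\ge2K$. With $c$ independent of $q$, this gives
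$$\partial_t\hat w^q-\operatorname{div}(\lambda G\nabla\hat w^q)+c\,|\nabla\hat w^{(q+1)/2}|^2\le0 .$$
Put $I_q(r)=\iint_{Q_r}\hat w^{q+1}$. Testing with the square of a cutoff and applying (3), we get
$$I_{q(1+\vartheta)}(r)\le\big(C(R-r)^{-2}I_q(R)\big)^{1+\vartheta},\qquad\tfrac34\le r<R<1,$$
with $C$ independent of $q$. Moser's iteration, starting from $I_{2K}(7/8)\le C(\Lambda)$, completes the proof. ∎

**Lemma 10.** Suppose that the proper Schur complements of $A$ are regular, and let $\alpha\in(0,\frac12]$ be smaller than their exponents. There is $\eta\in(0,\frac12)$ such that every local solution in $Q_8$ with $w\le1$ satisfies
$$w\le1-\eta\ \text{ in }Q_\eta\qquad\text{or}\qquad\|u(0)\|_{C^\alpha(B_1)}\le1/\eta .$$

*Proof.* Suppose that solutions $u_n$ violate both alternatives with $\eta_n\to0$. Put $v_n=\min(1-V(u_n),\frac12)\ge0$. By (19), applied to smooth convex approximations of $\max(V,\frac12)$,
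$$\partial_tv_n\ge\operatorname{div}(\lambda(u_n)G_n\nabla v_n).$$
The gradient of $v_n$ vanishes a.e. on $\{V(u_n)\le\frac12\}$. On that set we replace $\lambda(u_n)$ by $1$. The operator is then uniformly parabolic, uniformly in $n$.

We apply the weak Harnack inequality for nonnegative supersolutions [11]. For each compact $E\subset B_8\times(-64,0)$, it gives $\delta,C>0$ such that $\|v_n\|_{L^1(E)}\le C\operatorname{ess\,inf}_{Q_\delta}v_n$. The right side is at most $CK\eta_n$ for large $n$. Hence $w(u_n)\to1$ in measure.

By Lemma 4 and the Aubin–Lions lemma, along a subsequence $G_n$ converges uniformly and $u_n\to u$ in $L^2(Q_8)$. The limit is a local solution in each $Q_r$, $r<8$, and $w(u)\equiv1$.

Now (19) with $h(V)=V$ gives $\mathcal D=0$, that is, $u_i\nabla p_i=0$ for all $i$. So $\partial_tu=0$. Since $\nabla u_i=0$ a.e. on $\{u_i=0\}$, we also have $\sum_i\nabla u_i\cdot\nabla p_i=0$, whence $\nabla u=0$. Thus $u$ is a constant $k\ne0$.

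By Lemma 4, $u_n\to k$ in $L^2H^1(Q_4)$. Proposition 5 then bounds $\|u_n(0)\|_{C^\alpha(B_1)}$ for large $n$, a contradiction. ∎

**Conclusion of the proof.** We first show that $A$ is regular under the hypothesis of Lemma 10.

Let $u$ be a local solution in $Q_8$ with $w\le1$. Put $\theta=\eta/16$, and choose $\gamma\in(0,\alpha]$ with $\theta^\gamma\ge1-\eta$. If the first alternative holds, then
$$(1-\eta)^{-1}u\big(\theta x,\ \theta^2t/(1-\eta)\big)$$
is again a local solution in $Q_8$ with $w\le1$. Repeat this for as long as the first alternative holds.

After $i$ steps we have $|u(0)|\le C\theta^{i\gamma}$ on $B_{\theta^i}$. If the process stops after $i$ steps, the second alternative gives
$$\operatorname{osc}_{B_r}u(0)\le C\theta^{i\gamma}(r/\theta^i)^\alpha\le Cr^\gamma\qquad\text{for }r\le\theta^i .$$
Whether or not it stops, $\operatorname{osc}_{B_r}u(0)\le Cr^\gamma$ for all $r\le1$. By Proposition 9 and the scaling (4), this estimate applies at every point of $Q_{1/2}$ to any local solution in $Q_1$ with $\|u\|_{L^\infty L^1}\le\Lambda$, with constants depending on $\Lambda$. So $A$ is regular.

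It remains to check the hypothesis on Schur complements.

* For $m=1$ there are none. So positive scalars are regular, and hence so are positive diagonal matrices.
* For $m=2$ they are positive scalars. After dividing $A$ by $a_{12}$, if this is nonzero, we obtain (a).
* If all $d_i>0$, they have the form $\operatorname{diag}(d_i)_{i\in I}+(1+\sum_{j\in J}d_j^{-1})^{-1}\mathbf 1\mathbf 1^T$. These are positive multiples of smaller matrices of the same type. Induction on $m$ gives (b). ∎

## 6. Proof of Theorem 1

Let $\mathcal U$ be the interior of the set of regular matrices. By Theorem 2 it contains the matrices in (a) and (b). Let $A\in\mathcal U$, and let $u\not\equiv0$ be a weak solution.

**Part 2.** Fix a small radius $r_\Omega$ for which the charts of §2 are available. For $r\le r_\Omega$ put
$$\mathfrak m_r(t)=\sup_{0<s\le t}\ \sup_{x\in\overline\Omega}\int_{B_r(x)\cap\overline\Omega}\rho(s)\le\mathfrak m .$$
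Apply (4) at $(x_0,t)$, in a chart if necessary, with radius $R=\min\{r,(t\,\mathfrak m_r(t)/2)^{1/(N+2)}\}$ and amplitude $\mu=\mathfrak m_r(t)R^{-N}$. The result is a local solution in $Q_1$ whose $L^\infty L^1$ norm is at most $C(\Omega)$. Since $A$ is regular,
$$\|u(t)\|_\infty\le C\mu\le C\big(r^{-N}\mathfrak m_r(t)+\mathfrak m_r(t)^\vartheta\,t^{\vartheta-1}\big).\tag{20}$$
Taking $r=r_\Omega$ proves the first estimate. In particular, $\Theta(t)=\int_0^t\|u(s)\|_\infty\,ds$ is finite.

Now suppose $M_0=\|u^{in}\|_\infty<\infty$. We adapt an argument of Bénilan, Crandall and Pierre [12]. Since $A$ is symmetric, $\partial_t\rho=\frac12\Delta(u\cdot Au)$. Test this with a function $\psi$ such that
$$1_{B_r(x)}\le\psi\le1_{B_{Cr}(x)}\ \text{ on }\overline\Omega,\qquad\partial_\nu\psi=0\ \text{ on }\partial\Omega,\qquad|\Delta\psi|\le Cr^{-2}.$$
Near $\partial\Omega$, one takes $\psi$ radial in a chart centred on the boundary. We obtain
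$$\mathfrak m_r(t)\le CM_0r^N+Cr^{-2}\int_0^t\|u(s)\|_\infty\,\mathfrak m_r(s)\,ds .$$
By Gronwall's lemma, $\mathfrak m_r(t)\le CM_0r^N\exp(C\Theta(t)/r^2)$.

If $\Theta(t)\le r_\Omega^2$, choose $r^2=\Theta(t)$. Then (20) gives
$$\|u(s)\|_\infty\le CM_0+CM_0^\vartheta\,\Theta(t)^{1-\vartheta}s^{\vartheta-1}\qquad\text{for }s\le t.$$
Integrating in $s$ and using Young's inequality gives $\Theta(t)\le CM_0t$. Hence $\|u(t)\|_\infty\le CM_0$.

If $\Theta(t)>r_\Omega^2$, apply the previous case at the earlier time when $\Theta=r_\Omega^2$. This shows that $M_0t\ge c$. The first estimate of part 2 then gives $\|u(t)\|_\infty\le CM_0$.

**Part 3.** Regularity of $A$ and Lemma 4 bound $\|u(t)\|_{C^{\gamma}(\overline\Omega)}$ and $\int_t^{t+1}\|\nabla u\|_2^2$ for $t\ge\tau$, in terms of $A,\Omega,\mathfrak m,\tau$. Test the equation with a bump function of integral one supported within distance $r$ of $x$. For $s,t\ge\tau$ with $|t-s|\le1$, this gives
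$$|u(x,t)-u(x,s)|\le Cr^\gamma+Cr^{-1-N/2}|t-s|^{1/2}.$$
Choosing $r$ to be a small power of $|t-s|$ proves part 3, with a smaller exponent.

**Part 4.** The function $v=A^{1/2}u$ solves the linear system
$$\partial_tv=\operatorname{div}\big(A^{1/2}\operatorname{diag}(u)A^{1/2}\nabla v\big)$$
with the conormal boundary condition. Near any point where $\min_iu_i>0$, its coefficient matrix is symmetric, positive definite and Hölder continuous. Linear Schauder theory and the usual bootstrap give smoothness there.

Species with $\bar u_i=0$ vanish identically, and we omit them from the sums below. Let $H(t)=\sum_i\int_\Omega u_i\log(u_i/\bar u_i)\ge0$. Since $u$ is bounded for positive times, we may test with $\log(u_i+\epsilon)$ and let $\epsilon\to0$. This gives
$$H(t)+c\int_s^t\|\nabla u\|_2^2\le H(s),\qquad0<s<t.\tag{21}$$
Also $H\le\sum_i\|u_i-\bar u_i\|_2^2/\bar u_i\le C\|\nabla u\|_2^2$, and $H(1)\le C$ by part 2. So $H$ decays exponentially. By the Csiszár–Kullback inequality, so does $\|u-\bar u\|_1$. Interpolation with part 3 gives exponential decay in $L^\infty$.

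**Part 1.** First let $u^{in}$ be bounded. We use a standard construction. With $T(s)=\min(s_+,1/\epsilon)$, consider
$$\partial_tu_i=\operatorname{div}\big(\epsilon\nabla u_i+T(u_i)\nabla p_i\big)$$
with no-flux conditions. In the variable $A^{1/2}u$, the diffusion matrix is bounded, continuous and uniformly positive definite. Galerkin's method therefore gives a global solution. Testing with the negative part of $u_i$ shows that $u_i\ge0$.

Next test with $h_\delta'(u_i)$, where $h_\delta''=1/(T+\delta)$ and $h_\delta(1)=h'_\delta(1)=0$, and let $\delta\to0$. This bounds $\nabla u$ in $L^2(\Omega\times(0,\infty))$, uniformly for small $\epsilon$. Mass is conserved, so $u$ is bounded in $L^2H^1$ and the fluxes are bounded in $L^1$ on finite time intervals. The Aubin–Lions lemma allows us to let $\epsilon\to0$, giving a weak solution with datum $u^{in}$.

For measure data, choose bounded approximations with the same masses, and let $u_n$ be corresponding solutions. By part 3 and (21), a subsequence converges to a weak solution, locally uniformly on $\overline\Omega\times(0,\infty)$.

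For $t\le1$, part 2 gives $H(t)\le C\log(2/t)$ and $\|u_n(t)\|_2^2\le Ct^{\vartheta-1}$, uniformly in $n$. By (21),
$$\int_t^{2t}\!\!\int_\Omega|u_n||\nabla u_n|\le Ct^{\vartheta/2}\big(\log(2/t)\big)^{1/2}.$$
Summing over dyadic intervals shows that the $L^1$ norm of the flux on $\Omega\times(0,t)$ tends to zero as $t\to0$, uniformly in $n$. So the limit attains the prescribed initial datum. ∎
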